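# Prize-Collecting TSP below 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 3/2-approximation algorithm for the prize-collecting traveling salesperson problem, relative to its natural linear programming relaxation. The best previous ratio was 1.55576. This answers the question of Blauth, Klein and Nägele whether the Christofides–Serdyukov guarantee can be matched in the presence of penalties. Combining our algorithm with the TSP algorithm of Karlin, Klein and Oveis Gharan gives a ratio and an integrality gap strictly below 3/2. A ratio below 3/2 for prize-collecting stroll follows. The main new tool is a parity correction that also collects prizes, at no cost beyond the fractional join that pays for it.

## 1. Introduction

An instance of the *prize-collecting traveling salesperson problem* (PCTSP) consists of a complete graph $G=(V,E)$ with metric lengths $c\ge 0$, a root $r$, and penalties $\pi_v\ge0$, where $\pi_r=0$. A *tour* is a closed walk $C$ through $r$, possibly without edges. The task is to minimize
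$$\operatorname{val}(C)=c(C)+\pi(V\setminus V(C)).$$
Repeated visits can be shortcut, so this agrees with the usual formulation in terms of cycles. The natural relaxation is

$$
\begin{aligned}
\min\quad & c(x)+\sum_{v}\pi_v(1-y_v)\\
\text{s.t.}\quad & x(\delta(v))=2y_v && (v\ne r),\\
& x(\delta(S))\ge 2y_v && (v\in S\subseteq V\setminus\{r\}),\\
& x(\delta(r))\le 2,\quad y_r=1,\quad x,y\ge0.
\end{aligned}\tag{LP}
$$

Its constraints imply $y\le1$, and it can be solved in polynomial time. An algorithm is an *LP-relative $\alpha$-approximation* if its tour has value at most $\alpha$ times the optimum of (LP).

### Previous results

| Ratio | Authors |
|---|---|
| 2.5 | Bienstock, Goemans, Simchi-Levi and Williamson [2] |
| 2 | Goemans and Williamson [10] |
| ≈ 1.98 | Archer, Bateni, Hajiaghayi and Karloff [1] |
| 1.915 | Goemans [8] |
| 1.774 | Blauth and Nägele [4] |
| 1.599 | Blauth, Klein and Nägele [3] |
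| 1.55576 | Li [14] |

Metric TSP is the special case of very large penalties. For it, Christofides [5] and Serdyukov [19] obtained the ratio $3/2$. Karlin, Klein and Oveis Gharan obtained $3/2-10^{-36}$, deterministically and relative to the subtour LP [13]. Gurvits, Klein and Leake [12] raised the saving of the randomized algorithm to $10^{-34}$.

Blauth, Klein and Nägele [3] asked whether $3/2$ can be reached for PCTSP. They also gave a 1.6662-approximation for *prize-collecting stroll*, in which the walk has two prescribed endpoints. Li [15] later showed that a $\rho$-approximation for PCTSP yields a $(\rho+\varepsilon)$-approximation for prize-collecting stroll, for every fixed $\varepsilon>0$.

### New results

**Theorem 1.** *Given a feasible solution $(x,y)$ of (LP), one can compute in deterministic polynomial time a tour $C$ with*
$$
\operatorname{val}(C)\le \frac32\,c(x)+\sum_v\pi_v\left(\frac32(1-y_v)-\frac{(1-y_v)^2}{2-y_v}\right).
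$$
*In particular, PCTSP has an LP-relative $3/2$-approximation algorithm.*

The negative term lets us transfer any LP-relative improvement for TSP.

**Theorem 2.** *Fix a rational $\varepsilon\in(0,1/2]$. Suppose a polynomial-time algorithm for metric TSP returns tours of length at most $3/2-\varepsilon$ times the value of the subtour LP. Then PCTSP has an LP-relative $(3/2-\varepsilon^3/36)$-approximation algorithm, which is deterministic if the TSP algorithm is.*

**Corollary 3.** *PCTSP and prize-collecting stroll have deterministic polynomial-time $(3/2-10^{-110})$-approximation algorithms. The integrality gap of (LP) is at most $3/2-10^{-110}$.*

### The idea

Like Christofides' algorithm, ours builds a tree and then corrects its parities. In [3] and [14], the tree determines which vertices are visited. We let the parity correction visit further vertices.

Our bounds can be read as statements about probabilities. For total cost $\frac32c(x)$ we obtain a tree together with a fractional parity correction, and the tree misses a vertex $v$ with probability at most $2(1-y_v)/(2-y_v)$. For $y_v$ near 1 this loses a factor 2 on the penalty. We then round the fractional parity correction, without increasing its cost, so that it picks up each missed vertex with probability at least $y_v/4$. The factor becomes $2\cdot\frac34=\frac32$.

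Both steps use the moat-growing procedure of Goemans and Williamson [10] with rescaled penalties; uniform rescaling appears in [1]. Paying for parity correction with $x/2$ is due to Wolsey [20]. Supplementing such a vector with edges of a pruned tree follows [3]. Li [14] uses level sets of $y$, and the surplus degree of odd vertices, in a way related to our Section 5. The idea that parity correction can supply connectivity comes from the work of Sebő and van Zuylen on path TSP [18]. Degree-bounded joins were used for a different TSP variant in [7].

## 2. Notation and standard tools

All data are rational. We identify edge multisets with their incidence vectors, and write $c(a)=\sum_e c_ea_e$ for $a\in\mathbb R^E$. For an edge multiset $K$, let $V(K)$ be the set of its endpoints, $\operatorname{odd}(K)$ its set of odd-degree vertices, and $d_K(S)$ the number of its edges in $\delta(S)$. Then
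$$d_K(S)\equiv|S\cap\operatorname{odd}(K)|\pmod 2.$$

Let $Q$ be a vertex set of even size in a multigraph. A *$Q$-join* is an edge set $J$ with $\operatorname{odd}(J)=Q$. A *$Q$-cut* is a cut $\delta(S)$ with $|S\cap Q|$ odd. A *fractional $Q$-join* is a vector $z\ge0$ that has value at least 1 on every $Q$-cut. It is *minimal* if no other fractional $Q$-join $z'$ satisfies $z'\le z$.

Theorem 1 uses the following classical facts.

* **(F1)** A vector is a fractional $Q$-join if and only if it dominates a convex combination of $Q$-joins [6]. A minimum $Q$-cut can be found in polynomial time [16].
* **(F2)** In a multigraph with loops and arbitrary edge weights, a minimum-weight edge set with prescribed degrees can be found in polynomial time. This is the weighted factor problem; see [17].
* **(F3)** If linear functions can be optimized over a 0/1 polytope in polynomial time, then any rational point of the polytope can be written in polynomial time as a convex combination of polynomially many vertices [11].

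## 3. Proof of Theorem 1 from two propositions

**Proposition 4 (the tree).** *Let $(x,y)$ be feasible for (LP), and let $\sigma\in\mathbb Q_{\ge0}^V$. In polynomial time one can compute a tree $(W,T)$ with $r\in W$ and a vector $f\ge0$ supported on $T$, such that $z=x/2+f$ is a fractional $\operatorname{odd}(T)$-join and*
$$
c(T)+c(z)+\sigma(V\setminus W)\le\frac32\,c(x)+\sum_v\sigma_v\,\frac{2(1-y_v)}{2-y_v}.
$$

**Proposition 5 (parity correction that collects prizes).** *Let $\emptyset\neq R\subseteq V$, let $Q\subseteq R$ have even size, and let $z$ be a fractional $Q$-join. Let $y\in[0,1]^V$, and suppose that*
$$
z(\delta(v))\le2\quad\text{and}\quad z(\delta(S))\ge y_v\qquad\text{whenever } v\in S\subseteq V\setminus R.
$$
*In polynomial time one can compute a set $W\supseteq R$ and a multiset $H$ of edges within $W$, such that $\operatorname{odd}(H)=Q$, every vertex of $W$ is connected to $R$ in $(W,H)$, and*
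$$
c(H)+\pi(V\setminus W)\le c(z)+\sum_{v\notin R}\Bigl(1-\frac{y_v}4\Bigr)\pi_v .
$$

**Proof of Theorem 1.** Apply Proposition 4 with $\sigma_v=(1-y_v/4)\pi_v$. Let $(R,T)$ be the resulting tree, let $z$ be the resulting vector, and put $Q=\operatorname{odd}(T)$.

For $v\in S\subseteq V\setminus R$ we have $z(\delta(v))=y_v\le 1$ and $z(\delta(S))=x(\delta(S))/2\ge y_v$. So Proposition 5 applies and gives $W$ and $H$. The multigraph $(W,T+H)$ is connected, contains $r$, and has only even degrees. An Euler tour $C$ of it satisfies
$$
\begin{aligned}
\operatorname{val}(C)&\le c(T)+c(z)+\sigma(V\setminus R)\\
&\le \frac32\,c(x)+\sum_v\pi_v\,\frac{(4-y_v)(1-y_v)}{2(2-y_v)}.
\end{aligned}
$$
Since $4-y_v=3(2-y_v)-2(1-y_v)$, this is the stated bound. ∎

## 4. Moat growing

We describe the procedure of [10], keeping track of which vertex pays for each moat. Its input is a nonempty root set $R$ and a budget $b_v\ge0$ for each $v\notin R$.

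The procedure maintains a partition of $V$ into *clusters*, a forest $F$, and widths $w_S\ge0$. Initially the clusters are $R$ and the singletons outside $R$, and $F=\emptyset$ and $w=0$. A cluster disjoint from $R$ is *active* if one of its vertices has unspent budget, and *dead* otherwise. The cluster containing $R$ is neither. The *reduced length* of an edge is
$$\bar c_e=c_e-\sum_{S:\,e\in\delta(S)}w_S .$$

Repeat the first applicable step.

1. If an edge between two different clusters has reduced length 0, add it to $F$ and merge the two clusters.
2. If no cluster is active, stop.
3. Raise $w_S$ at unit rate for all active clusters $S$. Each of them charges its increase to one of its vertices with unspent budget. Continue until step 1 applies or some vertex exhausts its budget.

There are $O(|V|)$ steps, and each at most doubles the common denominator of the numbers involved. So the running time is polynomial.

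From now on $F$, $w$ and $\bar c$ denote the final values. We have $\bar c\ge0$, and $\bar c=0$ on $F$.

Let $\mathcal L$ be the family of all sets disjoint from $R$ that were clusters at some moment. It is laminar and contains all singletons outside $R$. Every other member is the union of two members, its *children*. For $S\in\mathcal L$, the edges of $F$ within $S$ form a spanning tree $F[S]$ of $S$. At any moment, the edges of $F$ between different current clusters are those that are added later, and they form a forest on the current clusters.

Let $w_{S,v}$ be the amount that $S\in\mathcal L$ charged to $v\in S$. Then
$$
\sum_{v\in S}w_{S,v}=w_S,\qquad \sum_{S\ni v}w_{S,v}\le b_v. \tag{1}
$$
A *dead set* is a member of $\mathcal L$ that was a dead cluster at some moment. Its vertices spent their entire budgets on its subsets. Hence, if $X$ is a union of dead sets and $v\in X$, then
$$
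\sum_{S:\,v\in S\subseteq X}w_{S,v}=b_v,\qquad\text{and}\qquad w_{S,v}=0\ \text{ if } S\not\subseteq X. \tag{2}
$$
Every $a\in\mathbb R^E$ satisfies
$$
c(a)=\bar c(a)+\sum_{S\in\mathcal L}w_S\,a(\delta(S)). \tag{3}
$$
Since $w_S$ is the time for which $S$ is active, every $K\subseteq F$ therefore satisfies
$$
c(K)=\int\sum_{S\text{ active at time }t}d_K(S)\,dt. \tag{4}
$$

Now let $A\supseteq R$. Call a vertex set *$A$-free* if it is disjoint from $A$. Let $F_A$ consist of those edges of $F$ that merged two clusters at least one of which was $A$-free.

**Lemma 6.**

*(a) Every vertex whose final cluster meets $A$ is connected to $A$ in $(V,F_A)$.*

*(b) Let $K\subseteq F_A$. At every moment, the current clusters satisfy*
$$
\begin{aligned}
\sum_{S\text{ active}}d_K(S)\le{}& 2\,\#\{S\text{ active and $A$-free}: d_K(S)>0\}\\
&+\#\{S\text{ dead and $A$-free}: d_K(S)=1\}.
\end{aligned}
$$

*Proof.* (a) An $A$-free cluster $S$ has $F[S]\subseteq F_A$. When it merges with a cluster that meets $A$, the merging edge also lies in $F_A$. The claim follows by induction over the merges.

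(b) Consider the forest that $F_A$ forms on the current clusters. No path in it joins two different clusters that meet $A$. Otherwise, the edge of that path that was added last would have merged two clusters meeting $A$, and so would not lie in $F_A$.

Thus, in the forest that $K$ forms on the current clusters, a component with $k\ge1$ edges contains at least $k$ clusters that are $A$-free. Summing over the components gives
$$
\sum_{S}d_K(S)\le 2\,\#\{S\text{ $A$-free}: d_K(S)>0\}.
$$
Every $A$-free cluster is active or dead. Move the degrees of the dead $A$-free clusters to the right-hand side. Each one of positive degree then contributes $2-d_K(S)$, which is 1 if $d_K(S)=1$ and at most 0 otherwise. ∎

**Lemma 7 (pruning).** *In polynomial time one can find $W\supseteq A$ and a set $K\subseteq F_A$ of edges within $W$ such that:*

*(i) every vertex of $W$ is connected to $A$ in $(W,K)$;*

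*(ii) $V\setminus W$ is a union of dead sets;*

*(iii) no $A$-free dead set $S$ has $d_K(S)=1$.*

*Proof.* Start with $W$ equal to the union of the final clusters that meet $A$, and let $K$ be the edges of $F_A$ within $W$. Lemma 6(a) gives (i). All other final clusters are dead, which gives (ii).

While some set $S$ violates (iii), delete its vertices from $W$ and their incident edges from $K$. This preserves (ii) and $A\subseteq W$. It also preserves (i), because a path with both ends outside $S$ cannot enter $S$ when $d_K(S)=1$. Each iteration deletes at least one edge. ∎

## 5. The tree: proof of Proposition 4

Grow moats with $R=\{r\}$ and budgets
$$b_v=\frac{\sigma_v}{2(2-y_v)}.$$
Apply Lemma 7 with $A=\{r\}$. The result is a tree $(W,T)$ with $r\in W$ and $T\subseteq F$. The set $V\setminus W$ is a union of dead sets, and no dead set $S$ has $d_T(S)=1$. Put $Q=\operatorname{odd}(T)$. For every vertex set $S$ that meets $W$, put
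$$\eta_S=\max\{y_v: v\in S\cap W\}.$$

**The fractional join.** For $\theta\in[0,1]$ let $A_\theta=\{v\in W:y_v\ge\theta\}$. This set contains $r$. All of $W$ lies in the final cluster of $r$. So, by Lemma 6(a), each $v\in Q$ has a path to $A_\theta$ in $F_{A_\theta}$, possibly without edges. The path lies in $T$, because both its ends are in $W$ and $T$ is a subtree of the forest $F$.

Let $J_\theta\subseteq T\cap F_{A_\theta}$ be the symmetric difference of these paths. The sets $\operatorname{odd}(J_\theta)$ and $Q$ agree outside $A_\theta$. Hence
$$
d_{J_\theta}(S)\equiv|S\cap Q|\equiv d_T(S)\pmod2\qquad\text{for every $A_\theta$-free set } S. \tag{5}
$$
Choose $J_\theta$ to depend only on $A_\theta$, and define
$$f=\int_0^1 J_\theta\,d\theta,\qquad z=\frac x2+f.$$
The integral is a convex combination of at most $|V|$ incidence vectors.

Consider a $Q$-cut $\delta(S)$, where we may assume $r\notin S$. Then $S$ meets $W$, and $x(\delta(S))/2\ge\eta_S$. For $\theta>\eta_S$ the set $S$ is $A_\theta$-free, so $d_{J_\theta}(S)\ge1$ by (5). Therefore
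$$z(\delta(S))\ge\eta_S+(1-\eta_S)=1,$$
and $z$ is a fractional $Q$-join.

**The joint cost of $T$ and $f$.** Fix a moment of the growth process. The edges of $T$ between different clusters form a tree on the clusters that meet $W$. One of these clusters contains $r$. Let $\mathcal N$ be the set of the others. The tree has $|\mathcal N|$ edges, so
$$\sum_{S\in\mathcal N}(d_T(S)-2)\le0.$$
A dead cluster in $\mathcal N$ has degree at least 2, and at least 3 if its degree is odd. Consequently
$$
\sum_{S\text{ active}}d_T(S)\le2\,\#\{S\in\mathcal N\text{ active}\}-\#\{S\text{ dead}:d_T(S)\text{ odd}\}.
$$
On the other hand, Lemma 6(b) and (5) give
$$
\sum_{S\text{ active}}d_{J_\theta}(S)\le2\,\#\{S\in\mathcal N\text{ active}:\eta_S<\theta\}+\#\{S\text{ dead}:d_T(S)\text{ odd}\}.
$$
When we add these two inequalities, the terms for dead clusters cancel. Integrating over time using (4), and then over $\theta$, we obtain
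$$
c(T)+c(f)\le\sum_{S\in\mathcal L:\,S\cap W\ne\emptyset}2(2-\eta_S)\,w_S .
$$

**Charging to the LP.** Apply (2) with $X=V\setminus W$. If $S$ meets $W$ and $w_{S,v}>0$, then $v\in W$, and so $y_v\le\eta_S$. Thus
$$
c(T)+c(f)\le\sum_{S:\,S\cap W\ne\emptyset}\ \sum_{v\in S}2(2-y_v)\,w_{S,v}.
$$
By (2) and the choice of budgets,
$$
\sigma(V\setminus W)=\sum_{S:\,S\cap W=\emptyset}\ \sum_{v\in S}2(2-y_v)\,w_{S,v}.
$$
For $v\in S\in\mathcal L$ we have
$$2(2-y_v)=2y_v+4(1-y_v)\le x(\delta(S))+4(1-y_v).$$
Adding the two sums and using (1) and (3) gives
$$
\begin{aligned}
c(T)+c(f)+\sigma(V\setminus W)&\le\sum_S w_S\,x(\delta(S))+4\sum_{v\ne r}(1-y_v)b_v\\
&\le c(x)+\sum_v\sigma_v\frac{2(1-y_v)}{2-y_v}.
\end{aligned}
$$
Adding $c(x)/2$ to both sides proves the proposition. ∎

## 6. Collecting prizes: proof of Proposition 5

An arbitrary decomposition of $z$ into joins is not good enough. It may cross a moat many times with small probability, and otherwise miss it. We first prevent this at single vertices, and then handle all moats at once.

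### 6.1 Joins with small degrees

**Lemma 8.** *Let $\zeta$ be a minimal fractional $Q$-join in a loopless multigraph. Let $N$ be a set of vertices disjoint from $Q$, with $\zeta(\delta(v))\le2$ for all $v\in N$. In polynomial time one can write $\zeta$ as a convex combination of $Q$-joins, each of which is a forest and has degree 0 or 2 at every vertex of $N$.*

*Proof.* By (F1) and minimality, $\zeta$ equals a convex combination $\sum_J\lambda_JJ$ of $Q$-joins. In any such representation, every join with $\lambda_J>0$ is a forest, since deleting a cycle would give a smaller fractional $Q$-join.

Choose a representation that minimizes
$$\sum_J\lambda_J\sum_u d_J(u)^2.$$
Let $J_1,J_2$ be two joins in its support, and put $\Delta(u)=d_{J_1}(u)-d_{J_2}(u)$. This number is even. We claim that $|\Delta(u)|\le2$ for all $u$.

Color $J_1\setminus J_2$ red and $J_2\setminus J_1$ blue. At each vertex $u$, form as many red–blue pairs of incident edges as possible. The remaining $|\Delta(u)|$ edges all have the same color; split them into *monochromatic pairs*. Following the pairs decomposes $J_1\triangle J_2$ into closed trails.

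Among all such pairings, choose one with the most trails. Then no trail uses two monochromatic pairs at the same vertex, since re-pairing those four edges would split it into two closed trails.

Suppose $|\Delta(v)|\ge4$, and let $Z$ be a trail that uses a monochromatic pair at $v$. The sets $J_1\triangle Z$ and $J_2\triangle Z$ are $Q$-joins whose incidence vectors sum to $J_1+J_2$. Compare their degree differences with those of $J_1,J_2$ at a vertex $u$.

* If $Z$ uses no monochromatic pair at $u$, the difference is unchanged.
* If $Z$ uses one, then $|\Delta(u)|\ge2$, and the new absolute difference is $\bigl||\Delta(u)|-4\bigr|\le|\Delta(u)|$. The inequality is strict at $v$.

The sum of the two degrees is unchanged at every vertex, so the total of the squared degrees decreases. Moving weight $\min\{\lambda_{J_1},\lambda_{J_2}\}$ from each old join to the corresponding new one contradicts the choice of the representation. This proves the claim.

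At $v\in N$ all degrees are even and their mean is at most 2. A join of degree at least 4 at $v$ would force another of degree 0, contradicting the claim. So $\zeta$ lies in the convex hull $P$ of the $Q$-joins that have degree at most 2 on $N$.

It remains to compute a representation. Let $m$ be the number of edges. Prescribe degree $h(v)=2$ on $N$, degree $h(v)=2m+1$ on $Q$, and degree $h(v)=2m$ elsewhere. Add $\lfloor h(v)/2\rfloor$ loops of weight 0 at each vertex $v$. After their loops are deleted, the edge sets with the prescribed degrees are exactly the vertices of $P$. By (F2) and (F3), we can therefore write $\zeta$ as a convex combination of vertices of $P$ in polynomial time. These joins are forests by the first paragraph. ∎

### 6.2 A join that visits the moats

Assume the hypotheses of Proposition 5. Grow moats with root set $R$ and budgets
$$b_v=\pi_v/4.$$
In the rest of this section, $\mathcal L$, $F$, $w$ and $\bar c$ refer to this run. For an edge set $J$, let $\tau_J(S)=1$ if $S\cap V(J)\ne\emptyset$, and let $\tau_J(S)=0$ otherwise.

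**Lemma 9.** *In polynomial time one can compute an explicit probability distribution on $Q$-joins $J$ of $G$ such that:*

*(a) every vertex of $V(J)$ is connected to $Q$ in $J$;*

*(b) $\mathbb E[\bar c(J)]\le\bar c(z)$;*

*(c) for every $S\in\mathcal L$,*
$$\mathbb E\bigl[d_J(S)-2\tau_J(S)\bigr]\le\max\{0,\ z(\delta(S))-1\}.$$

*Proof.* For a partition $\mathcal D$ of $V\setminus R$ into members of $\mathcal L$, let $G_{\mathcal D}$ be the multigraph obtained by contracting each member of $\mathcal D$ and deleting loops. The vertices of $R$ are not contracted. We identify the edges of $G_{\mathcal D}$ with the corresponding edges of $G$.

**Contraction.** Start with the partition $\mathcal D$ into singletons and with $\zeta=z$. Then run the following loop.

1. Decrease $\zeta$ to a minimal fractional $Q$-join of $G_{\mathcal D}$.
2. If some $S\in\mathcal L$ has both children in $\mathcal D$ and $\zeta(\delta(S))\le2$, replace the two children by $S$, set $\zeta$ to 0 on the edges within $S$, and return to step 1. Otherwise stop.

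The loop maintains $\zeta\le z$ and $\zeta(\delta(D))\le2$ for all $D\in\mathcal D$. It also maintains that $\zeta$ is a fractional $Q$-join of $G_{\mathcal D}$, because contracting vertices outside $Q$ only removes cut constraints. There are at most $|V|$ iterations.

To perform step 1 when $Q\neq\emptyset$, process each edge $e$ once: set $\zeta_e=0$, compute the minimum $Q$-cut value $\mu$, and reset $\zeta_e=\max\{0,1-\mu\}$. Afterwards every edge with positive value lies in a $Q$-cut of value 1, so $\zeta$ is minimal. The common denominator does not grow. If $Q=\emptyset$, set $\zeta=0$.

**The distribution.** Fix the final $\mathcal D$ and $\zeta$. Apply Lemma 8 to $G_{\mathcal D}$ with $N=\mathcal D$. This gives a random $Q$-join $J'$ of $G_{\mathcal D}$ with $\mathbb E[J']=\zeta$. It is a forest, and it has degree 0 or 2 at each $D\in\mathcal D$.

For each $D$ of degree 2, the two edges of $J'$ at $D$ have one endpoint each in $D$. Let $P_D$ be the path in the tree $F[D]$ between these endpoints. It is a single vertex if they coincide. Let $J$ be the union of $J'$ and all the paths $P_D$. Then $J$ is a $Q$-join of $G$.

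Every component of the forest $J'$ that has an edge has a leaf, and all leaves lie in $Q$. Inserting the paths preserves connectivity, which proves (a). The paths have reduced length 0, so $\mathbb E[\bar c(J)]=\bar c(\zeta)\le\bar c(z)$. This proves (b).

For (c) we distinguish two cases.

*Case 1: $S$ is contained in some $D\in\mathcal D$.* If $D$ has degree 0 in $J'$, then $d_J(S)=\tau_J(S)=0$. Otherwise, the edges of $J$ with an endpoint in $D$ are those of $P_D$ and one further edge at each end of $P_D$. Since $F[S]$ is a subtree of $F[D]$, the vertices of $P_D$ that lie in $S$ are consecutive on $P_D$. So $d_J(S)=2\tau_J(S)$ in every outcome, and (c) holds.

*Case 2: $S$ is contained in no member of $\mathcal D$.* By laminarity, $S$ is a union of members of $\mathcal D$. No path $P_D$ crosses $\delta(S)$, so
$$\mathbb E[d_J(S)]=\zeta(\delta(S))\le z(\delta(S)).$$

Among the members of $\mathcal L$ that lie within $S$ and are contained in no member of $\mathcal D$, choose an inclusion-minimal one, $S'$. It is not a singleton. Each child of $S'$ lies in a member of $\mathcal D$. By laminarity that member is a proper subset of $S'$, and so it equals the child. Thus both children of $S'$ belong to $\mathcal D$.

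Because the loop stopped, $\zeta(\delta(S'))>2$. Hence one child $D$ has $\zeta(\delta(D))>1$. Its degree in $J'$ is 0 or 2, and $D\subseteq S$. Therefore
$$
\mathbb E[\tau_J(S)]\ge\Pr[d_{J'}(D)=2]=\frac{\zeta(\delta(D))}2>\frac12 .
$$
It follows that $\mathbb E[d_J(S)-2\tau_J(S)]\le z(\delta(S))-1$. ∎

### 6.3 Completing the proof

For each join $J$ in the distribution of Lemma 9, apply Lemma 7 with $A=R\cup V(J)$. Let $W$ and $K$ be the result, and put
$$H=J+2K.$$
Then $\operatorname{odd}(H)=Q$. By Lemmas 7(i) and 9(a), every vertex of $W$ is connected to $R$ in $(W,H)$.

Lemma 6(b), Lemma 7(iii) and (4) give
$$
2c(K)\le4\sum_{S\text{ $A$-free},\ S\cap W\ne\emptyset}w_S .
$$
Lemma 7(ii), (2) and the choice of budgets give
$$
\pi(V\setminus W)=4\sum_{S:\,S\cap W=\emptyset}w_S .
$$
The sets in the last sum are also $A$-free. A member $S$ of $\mathcal L$ is $A$-free exactly when $\tau_J(S)=0$. Using (3), we get
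$$
\begin{aligned}
c(H)+\pi(V\setminus W)&\le c(J)+4\sum_S w_S\bigl(1-\tau_J(S)\bigr)\\
&\le \bar c(J)+\sum_S w_S\bigl(4+d_J(S)-2\tau_J(S)\bigr).
\end{aligned}
$$

For $v\in S\in\mathcal L$, the hypotheses give $y_v\le\min\{1,z(\delta(S))\}$. Hence
$$\max\{0,\ z(\delta(S))-1\}\le z(\delta(S))-y_v .$$
Take expectations, and apply Lemma 9 together with (1) and (3):
$$
\begin{aligned}
\mathbb E\bigl[c(H)+\pi(V\setminus W)\bigr]
&\le\bar c(z)+\sum_S\sum_{v\in S}w_{S,v}\bigl(4+z(\delta(S))-y_v\bigr)\\
&=c(z)+\sum_{v\notin R}(4-y_v)\sum_{S\ni v}w_{S,v}\\
&\le c(z)+\sum_{v\notin R}\Bigl(1-\frac{y_v}4\Bigr)\pi_v .
\end{aligned}
$$
The distribution has polynomial support, so we can try every $J$ and return the best pair $(W,H)$. This proves Proposition 5 and completes the proof of Theorem 1. ∎

## 7. Below 3/2

The *subtour LP* on a set $A$ of at least three vertices minimizes the length of a nonnegative edge vector on $A$ that has degree 2 at each vertex and value at least 2 on each nontrivial cut. We use the following standard consequence of the parsimonious property [9], which also underlies threshold rounding [2].

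* **(F4)** If $x'\in\mathbb R^E_{\ge0}$ has value at least 2 on every cut of $G$ that separates two vertices of $A$, then the subtour LP on $A$ has value at most $c(x')$.

**Proof of Theorem 2.** Let $(x,y)$ be an optimal solution of (LP). Put
$$u_v=1-y_v,\qquad s=\frac\varepsilon3,\qquad p=\frac{s^2}2=\frac{\varepsilon^2}{18}.$$
We compute two tours and return the better one.

The first tour $C_1$ comes from Theorem 1. It satisfies
$$
\operatorname{val}(C_1)\le\frac32c(x)+\sum_v\pi_v\Bigl(\frac32u_v-\frac{u_v^2}{1+u_v}\Bigr).
$$

For the second, let $A=\{v:u_v\le s\}$, which contains $r$. The vector $x'=x/(1-s)$ satisfies the hypothesis of (F4). If $|A|\ge3$, the TSP algorithm gives a tour $C_2$ on $A$ of length at most $(3/2-\varepsilon)c(x')$. If $|A|\le2$, the obvious tour has length at most $c(x')$, since for $A=\{r,v\}$ the capacities $x'$ support an $r$–$v$ flow of value 2. Because $(3/2-\varepsilon/2)(1-s)\ge3/2-\varepsilon\geq 1$, in both cases
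$$
\operatorname{val}(C_2)\le\Bigl(\frac32-\frac\varepsilon2\Bigr)c(x)+\sum_{v:\,u_v>s}\pi_v .
$$

Average the two bounds with weights $1-p$ and $p$. The coefficient of $c(x)$ is
$$\frac32-\frac{p\varepsilon}2=\frac32-\frac{\varepsilon^3}{36}.$$
For the penalties, note that $s\le1/6$ and $p\le1/72$. If $u_v>s$, then
$$
(1-p)\frac{u_v^2}{1+u_v}\ge(1-p)\frac{s^2}{1+s}\ge\frac{s^2}2=p .
$$
So the negative term for $C_1$ pays for the penalty of $v$ in $C_2$. For every vertex $v$, the coefficient of $\pi_v$ is therefore at most
$$
\frac32(1-p)u_v=\Bigl(\frac32-\frac{\varepsilon^2}{12}\Bigr)u_v\le\Bigl(\frac32-\frac{\varepsilon^3}{36}\Bigr)u_v .
$$
The better tour has value at most this average, which proves the theorem. ∎

**Proof of Corollary 3.** By [13, Theorem 1.1], the hypothesis of Theorem 2 holds for $\varepsilon=10^{-36}$ with a deterministic algorithm. Since $10^{-108}/36>2\cdot10^{-110}$, PCTSP has a deterministic LP-relative $(3/2-2\cdot10^{-110})$-approximation algorithm. This also bounds the integrality gap. For prize-collecting stroll, apply Li's reduction [15, Corollary 1.1] with additive loss $10^{-110}$. ∎

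The guarantee for prize-collecting stroll is relative to the optimum, not to its LP relaxation. Theorem 2 turns a saving of $\varepsilon$ for TSP into a saving of order $\varepsilon^3$. Whether PCTSP reduces to TSP with arbitrarily small loss, as also asked in [3], remains open.
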